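\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\mfS}{\mathfrak{S}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ker}{\operatorname{Ker}}
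\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gdim}{\operatorname{G-dim}}
\newcommand{\lot}{\otimes^{\mathbf{L}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}

\begin{document}

\title[Non-transitivity of Gorenstein dimension]{Non-transitivity of Gorenstein dimension and the number of semidualizing modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a composite of local homomorphisms of finite G-dimension can have infinite G-dimension, even if the rings are finite dimensional algebras and the first homomorphism is flat. This answers a question raised by Avramov and Foxby in 1997. We also determine all the semidualizing modules over a large family of trivial extensions. As applications, every positive integer is the number of semidualizing modules of some Cohen--Macaulay local ring, so that this number need not be a power of two; every finite acyclic relation occurs as a reflexivity relation between semidualizing modules; and the cotorsion cuts attached to the semidualizing modules of a ring can be completely independent of one another.
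\end{abstract}

\maketitle

\section*{\textbf{Introduction}}

Over a commutative noetherian local ring $R$, the totally reflexive modules and the modules of finite projective dimension seldom form a complete cotorsion pair in the category of finitely generated modules. By Auslander--Buchweitz theory \cite{ABu}, they do behave like one along the modules of finite G-dimension. Huerta, Mendoza and P\'erez \cite{HMP} axiomatized this situation with the notion of a cotorsion pair \emph{cut along} a subcategory. In their language, the modules of finite G-dimension are the maximal cut of the pair above. Replacing $R$ by a semidualizing module $C$ gives another pair, whose maximal cut consists of the modules of finite G$_C$-dimension. It is natural to ask whether these Gorenstein cuts are preserved by restriction of scalars, as Gorenstein flatness is along the open immersions used in \cite[Section 5]{HMP}. One may also ask how many such cuts a ring has, and how they compare. Both questions are long-standing problems of Gorenstein homological algebra.

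Our first goal is to settle the \emph{transitivity question} of Avramov and Foxby \cite[(4.8)]{AF}; see also the survey \cite{CFH}. If two local homomorphisms $Q \to S$ and $S \to R$ have finite G-dimension, does their composite have finite G-dimension? The answer is known to be yes when $S \to R$ has finite flat dimension, and when $Q \to S$ is quasi-Gorenstein \cite{AF}. We prove that it is no in general. Over any field, there are a local algebra $Q$ of dimension $14$ and a finitely generated module which is totally reflexive over $S = Q \otimes_k Q$, but has infinite G-dimension over $Q$.

Our second goal is to find out what the set $\mfS(R)$ of isomorphism classes of semidualizing modules can look like. This set is finite, by a theorem of Nasseh and Sather-Wagstaff \cite{NS1}. The work of Gerko \cite{Ge}, and computations such as those for determinantal rings \cite{SW1}, suggest that it is a Boolean lattice under the reflexivity relation. In particular, it has been asked whether this relation is transitive \cite{Ge,FST}, and whether $|\mfS(R)|$ is always a power of two \cite{SW2}. To our knowledge these questions were open. We answer both negatively, and we determine exactly what can happen:
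\begin{itemize}
\item for finite dimensional local algebras, the possible values of $|\mfS(R)|$ are $1$ and all the positive even integers;
\item for Cohen--Macaulay local rings, every positive integer is a possible value;
\item a finite reflexive relation occurs among the semidualizing modules of a finite dimensional local algebra if, and only if, it has no oriented cycles other than loops.
\end{itemize}

Several earlier ideas enter the proofs. Acyclic complexes of finite free modules whose duals are not acyclic were discovered by Jorgensen and \c{S}ega \cite{JS}, and were studied further in \cite{CV}. For free modules of infinite rank, Iyengar and Krause \cite{IK} showed that such complexes are abundant. Infinitely generated modules can behave very differently from finitely generated ones in this subject (see \cite{KMOT} for a recent instance), and the tensor product of two unbounded complexes is in general of infinite rank. We avoid this by constructing a \emph{periodic} example, which can be multiplied with its dual in the manner of matrix factorizations \cite{Yo}. The harder part of the counting problem is to rule out unexpected semidualizing modules. For this we combine a version of Gulliksen's formula for Poincar\'e series over trivial extensions \cite{Gu} with the product formula for Poincar\'e series of semidualizing modules \cite{Ch}. The closest results we know are the Tor-vanishing theorems of \cite{NY,NS2,AINS}, which concern rings such as $S \ltimes k$ and fiber products, where there are at most two semidualizing modules.

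\subsection*{Organization}

Section \ref{sec:prelim} collects the background on semidualizing modules, cotorsion cuts and periodic complexes.

In Section \ref{sec:periodic} we construct a periodic acyclic complex whose dual is not acyclic (Proposition \ref{prop:U}), and we deduce the answer to the transitivity question in Theorem \ref{theo:transitivity}.

Section \ref{sec:trivial} deals with trivial extensions $S \ltimes X$ in which $X$ has a free summand of large rank. Its main result, Theorem \ref{theo:classification}, lists their semidualizing modules.

In Section \ref{sec:realization} we prove two realization theorems. The first (Theorem \ref{theo:first}) prescribes the Auslander classes to which a module belongs. The second (Theorem \ref{theo:second}) prescribes the semidualizing modules of a ring.

Section \ref{sec:applications} contains the applications: the possible numbers of semidualizing modules (Theorems \ref{theo:even} and \ref{theo:all}), the possible reflexivity relations (Theorem \ref{theo:relations}), and the consequences for cotorsion cuts and direct images.

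\subsection*{Conventions}

Throughout, $k$ is an arbitrary field and $\otimes$ means $\otimes_k$. Rings are commutative, noetherian and local. Modules are finitely generated unless otherwise specified. We use the following terminology and notation:
\begin{itemize}
\item An \emph{algebra} is a finite dimensional commutative local $k$-algebra with residue field $k$, and $\dim$ denotes dimension over $k$.
\item $D = \Hom_k(-,k)$, and $\omega_A = DA$ is the dualizing module of an algebra $A$.
\item $P^A_M(t) = \sum_{i \geq 0} \dim \Tor^A_i(k,M)\, t^i$ is the Poincar\'e series of an $A$-module $M$.
\item $A \ltimes X$ is the trivial extension of $A$ by a module $X$, so that $X$ is an ideal of square zero. We write $A[\eps] = A \ltimes A = A \otimes k[\eps]$, where $\eps^2 = 0$.
\item $\mcX^\wedge$ is the class of modules with a finite resolution by modules in a class $\mcX$.
\end{itemize}
Complexes are indexed homologically, and $\simeq$ denotes isomorphism in the derived category.

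\section{\textbf{Preliminaries}}\label{sec:prelim}

We recall some standard material, for which \cite{Ch} and \cite{CFH} are general references.

\subsection*{Semidualizing modules}

An $R$-module $C$ is \emph{semidualizing} if the homothety map $R \to \RHom_R(C,C)$ is an isomorphism. Such a module is faithful, and so it is free whenever it is cyclic. Over a Cohen--Macaulay ring every semidualizing complex is a shift of a semidualizing module \cite{Ch}, so our results on $\mfS(R)$ hold for complexes as well.

Over an algebra $A$ one has $D\Tor^A_i(M,DN) \cong \Ext^i_A(M,N)$. Hence, if $C$ is semidualizing then so is $DC$, and $C \lot_A DC \simeq \omega_A$. Tensoring minimal free resolutions gives
\begin{equation}\label{eq:product}
P^A_C(t)\, P^A_{DC}(t) = P^A_{\omega_A}(t).
\end{equation}

\subsection*{Total reflexivity and Auslander classes}

Let $C$ be a semidualizing $R$-module. A module $M$ is \emph{totally $C$-reflexive} if
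\[
\Ext^i_R(M,C) = 0 = \Ext^i_R(\Hom_R(M,C),C) \quad \text{for all } i > 0
\]
and the biduality map $M \to \Hom_R(\Hom_R(M,C),C)$ is bijective. We denote the class of these modules by $\mcG_C$. The \emph{G$_C$-dimension} is the resolution dimension with respect to $\mcG_C$. For $C = R$ one speaks of totally reflexive modules and of the G-dimension, written $\Gdim_R$. A module-finite local homomorphism $R \to S$ has finite G-dimension in the sense of \cite{AF} exactly when $\Gdim_R S < \infty$. Over an algebra $\mcG_C^\wedge = \mcG_C$, by the Auslander--Bridger formula \cite{AB,Go}.

The \emph{Auslander class} $\mcA_C$ consists of the modules $M$ such that
\[
\Tor^R_i(C,M) = 0 = \Ext^i_R(C,C \otimes_R M) \quad \text{for all } i > 0
\]
and the natural map $M \to \Hom_R(C,C \otimes_R M)$ is bijective. It contains the free modules, and it is closed under finite direct sums and direct summands. Over an algebra, the duality $D$ gives
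\begin{equation}\label{eq:GA}
\mcG_C = \mcA_{DC}.
\end{equation}
If $C$ and $C'$ are semidualizing over algebras $A$ and $A'$, the K\"unneth formula shows that $C \otimes C'$ is semidualizing over $A \otimes A'$. It also shows that, for nonzero modules $M$ and $M'$,
\begin{equation}\label{eq:kunneth}
M \otimes M' \in \mcA_{C \otimes C'} \iff M \in \mcA_C \text{ and } M' \in \mcA_{C'}.
\end{equation}

For $E, E' \in \mfS(R)$ we write $E \preceq E'$ if $E$ is totally $E'$-reflexive. This is the \emph{reflexivity relation}. The next lemma is known \cite{Ge,FST}; we include a proof for convenience.

\begin{lemma}\label{lem:divisibility}
The following conditions are equivalent for semidualizing modules $E$ and $E'$ over an algebra $A$:
\begin{enumerate}
\item[(a)] $E \preceq E'$.
\item[(b)] $G \lot_A E \simeq E'$ for some semidualizing module $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Between any two nonzero $A$-modules there is a nonzero homomorphism. Thus, for $L \neq 0$, the functor $\RHom_A(L,-)$ reflects isomorphisms between complexes with homology bounded above, and $\RHom_A(-,L)$ reflects isomorphisms between complexes with homology bounded below.

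Assume (a). Put $G = \Hom_A(E,E')$ and let $\mu \colon G \lot_A E \to E'$ be the evaluation map. By adjunction and biduality, $\RHom_A(\mu,E')$ is identified both with the homothety map of $G$ and with that of $E$. Hence it is an isomorphism, $G$ is semidualizing, and $\mu$ is an isomorphism.

Assume (b). The adjoint map $G \to \RHom_A(E,E')$ becomes the identity of $A$ after applying $\RHom_A(G,-)$, so it is an isomorphism. By symmetry, so is $E \to \RHom_A(G,E')$. The latter is now the biduality map of $E$, which proves (a).
\end{proof}

\subsection*{Cotorsion cuts}

Let $\mcX$ and $\mcY$ be classes of modules closed under direct summands. Following \cite[Definition 2.1]{HMP}, a class $\mcS$ is a \emph{cotorsion cut} for $(\mcX,\mcY)$ if $\mcX \cap \mcS = {}^{\perp_1}\mcY \cap \mcS$, $\mcY \cap \mcS = \mcX^{\perp_1} \cap \mcS$, and every $M \in \mcS$ fits in exact sequences
\[
0 \to Y \to X \to M \to 0 \qquad \text{and} \qquad 0 \to M \to Y' \to X' \to 0
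\]
with $X, X' \in \mcX$ and $Y, Y' \in \mcY$. If $C$ is semidualizing, then $(\mcG_C,\add C)$ is a left Frobenius pair in the sense of \cite{BMPS}. Therefore $\mcG_C^\wedge$ is a cotorsion cut for $(\mcG_C,(\add C)^\wedge)$, by \cite[Proposition 2.3]{HMP}. The first of the two sequences shows that it is the maximal one. We call it the \emph{Gorenstein cut of $C$}.

\subsection*{Periodic complexes}

A \emph{periodic complex} over an algebra $A$ is a $\mathbb{Z}/2$-graded complex of $A$-modules. We also regard it as a $\mathbb{Z}$-graded complex of period two. If $T$ and $T'$ are periodic complexes over $A$ and $A'$, we denote by $T \boxtimes T'$ their $\mathbb{Z}/2$-graded tensor product over $k$, with the usual sign rule. This is a periodic complex over $A \otimes A'$, and it consists of finite free modules if $T$ and $T'$ do. Over $k$, each complex is the direct sum of its homology and a contractible complex, and so
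\begin{equation}\label{eq:box}
H(T \boxtimes T') \cong H(T) \otimes H(T')
\end{equation}
as $\mathbb{Z}/2$-graded vector spaces. For a complex $T$ of finite free modules we put $T^* = \Hom_A(T,A)$. Note that $T^* \cong D(\omega_A \otimes_A T)$.

\begin{lemma}\label{lem:periodic}
Let $T$ be an acyclic periodic complex of finite free modules over an algebra $A$, let $M = \Coker(T_1 \to T_0)$, and let $C$ be semidualizing. Then $M \in \mcA_C$ if, and only if, $C \otimes_A T$ is acyclic.
\end{lemma}

\begin{proof}
We have $\Tor^A_i(C,M) = H_i(C \otimes_A T)$ for $i > 0$. By periodicity, this gives the ``only if'' part.

Conversely, suppose that $C \otimes_A T$ is acyclic, and put $M_j = \Coker(T_{j+1} \to T_j)$. For every $j$ there is an exact sequence
\[
0 \to C \otimes_A M_{j+1} \to C \otimes_A T_j \to C \otimes_A M_j \to 0 .
\]
Since $C \otimes_A M_j$ is the kernel of $C \otimes_A T_{j-1} \to C \otimes_A T_{j-2}$, and $\Hom_A(C,C \otimes_A T) = T$ is acyclic, the natural map $M_j \to \Hom_A(C,C \otimes_A M_j)$ is bijective. So the displayed sequence stays exact under $\Hom_A(C,-)$. As $\Ext^{i}_A(C,C \otimes_A T_j) = 0$ for $i > 0$, we get $\Ext^1_A(C,C \otimes_A M_{j+1}) = 0$ for every $j$. The higher Ext modules vanish by dimension shifting.
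\end{proof}

\section{\textbf{Peri-odic complexes and the transitivity question}}\label{sec:periodic}

Our starting point is a fact from linear algebra: the flip of $k^2 \otimes k^2$ is invertible, while its transpose with respect to one factor has rank one.

\begin{definition}\label{def:Q}
Let $a \geq 4$ and $b \geq 0$ be integers. Put $B = k \ltimes k^a$ and $A = B[\eps]$. Fix a basis of the maximal ideal of $B$, and call four of its members $x_{11}, x_{12}, x_{21}, x_{22}$. Let $V$ be the $A$-module with $k$-basis $y_1, y_2, z_1, z_2$ and action
\[
x_{ij}\, y_l = \delta_{il}\, z_j, \qquad x_{ij}\, z_l = 0,
\]
on which $\eps$ and the other members of the basis act as zero. We set
\[
Q(a,b) := A \ltimes (A^b \oplus V).
\]
Let $\bx$ be the $2 \times 2$ matrix $(x_{ij})$. We denote by $U$ the following periodic complex over $Q = Q(a,b)$:
\[
\cdots \longrightarrow Q^2 \xrightarrow{\ \eps + \bx\ } Q^2 \xrightarrow{\ \eps - \bx\ } Q^2 \xrightarrow{\ \eps + \bx\ } Q^2 \longrightarrow \cdots .
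\]
\end{definition}

This is indeed a complex, since $\eps^2 = 0$ and $\bx^2 = 0$.

\begin{proposition}\label{prop:U}
The following assertions hold for $Q = Q(a,b)$:
\begin{enumerate}
\item The complexes $U$ and $\omega_Q \otimes_Q U^*$ are acyclic.
\item The complexes $U^*$ and $\omega_Q \otimes_Q U$ have homology of dimension $6$ in every degree.
\end{enumerate}
\end{proposition}

\begin{proof}
By duality, it suffices to treat $U$ and $U^*$. The differentials of $U^*$ are $\eps \pm \bx^{\mathsf{T}}$. All these matrices have entries in $A$, so both complexes split according to the decomposition $Q = A^{b+1} \oplus V$ of $A$-modules.

Consider first a summand $A$. Let $\mathbf{y}$ be one of the matrices $\pm\bx$, $\pm\bx^{\mathsf{T}}$. For $v, w \in B^2$ we have
\[
(\eps + \mathbf{y})(v + \eps w) = \mathbf{y}v + \eps(v + \mathbf{y}w).
\]
If this is zero, then $v + \eps w = (\eps - \mathbf{y})w$. So the summands $A$ contribute no homology to $U$ or to $U^*$.

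On $V^2$ the element $\eps$ acts as zero, and both $\bx$ and $\bx^{\mathsf{T}}$ kill $\langle z_1,z_2 \rangle^2$. Let $v = (v_1,v_2)$ with $v_j = \sum_l c_{jl}\, y_l$ and $c_{jl} \in k$. Then
\[
(\bx v)_i = \sum_j x_{ij} v_j = \sum_j c_{ji}\, z_j, \qquad
(\bx^{\mathsf{T}} v)_j = \sum_i x_{ij} v_i = (c_{11} + c_{22})\, z_j .
\]
Thus, on the $8$-dimensional space $V^2$, the matrix $\bx$ has rank $4$ and $\bx^{\mathsf{T}}$ has rank $1$. In each degree the homology has dimension $8 - 4 - 4 = 0$ for $U$, and $8 - 1 - 1 = 6$ for $U^*$.
\end{proof}

\begin{theorem}\label{theo:transitivity}
Let $Q = Q(4,0)$, which has dimension $14$. Regard $S = Q \otimes Q$ as a free $Q$-algebra via the first factor. There is a finitely generated $S$-module $M$ for which the following assertions hold:
\begin{enumerate}
\item $M$ is totally reflexive over $S$.
\item $\Ext^i_Q(M,Q) \neq 0$ for every $i > 0$. In particular, $\Gdim_Q M = \infty$.
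\item $M$ has infinite G$_C$-dimension for the semidualizing $S$-module $C = Q \otimes \omega_Q$.
\item The local homomorphisms $Q \to S$ and $S \to S \ltimes M$ have finite G-dimension, but their composite does not.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $T = U \boxtimes U^*$ and $M = \Coker(T_1 \to T_0)$. We use \eqref{eq:box} and Proposition \ref{prop:U} repeatedly. The complex $T$ is acyclic because its first factor is. The complex
\[
\omega_S \otimes_S T = (\omega_Q \otimes_Q U) \boxtimes (\omega_Q \otimes_Q U^*)
\]
is acyclic because its second factor is. Hence $M \in \mcA_{\omega_S} = \mcG_S$, by Lemma \ref{lem:periodic} and \eqref{eq:GA}. This proves (1).

On the other hand, the complex
\[
\omega_Q \otimes_Q T = DC \otimes_S T = (\omega_Q \otimes_Q U) \boxtimes U^*
\]
has homology of dimension $2 \cdot 6 \cdot 6 = 72$ in every degree. Since $T_{\geq 0}$ is also a free resolution of $M$ over $Q$, we get $\Ext^i_Q(M,Q) \cong D\Tor^Q_i(\omega_Q,M) \neq 0$ for $i > 0$. This proves (2). Lemma \ref{lem:periodic} also gives $M \notin \mcA_{DC} = \mcG_C$, which is (3).

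For (4), note that $S$ is free over $Q$. The module $S \ltimes M = S \oplus M$ is totally reflexive over $S$ by (1), and it has infinite G-dimension over $Q$ by (2).
\end{proof}

\section{\textbf{Semidualizing modules over trivial extensions}}\label{sec:trivial}

In this section, $S$ is an algebra, $X$ is an $S$-module, and $R = S \ltimes X$. Thus $S$ is both a subring and a quotient of $R$. We show that if $X$ has a free summand of large rank, then every semidualizing $R$-module, or else its dual, comes from $S$.

\subsection*{Some technical lemmas}

Let $L$ be an $R$-module with minimal free resolution $F$, and put $W = S \otimes_R F$. This is a minimal complex of free $S$-modules with $H_j(W) = \Tor^R_j(S,L)$. There is an exact sequence of complexes of $S$-modules
\begin{equation}\label{eq:ses}
0 \to X \otimes_S W \to F \to W \to 0,
\end{equation}
which yields
\begin{equation}\label{eq:shift}
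H_{j+1}(W) \cong H_j(X \otimes_S W) \quad \text{for every } j \geq 1.
\end{equation}

\begin{lemma}\label{lem:pole}
Suppose that $X$ has a free direct summand of rank $N > \ell := \dim S$, and let $\Delta$ be the complex disc $|t| < 1/\ell$. The Poincar\'e series of every $S$-module converges on $\Delta$. Moreover, there is a positive real number $\rho \in \Delta$ such that the following hold for every $R$-module $L$:
\begin{enumerate}
\item $P^R_L$ extends to a meromorphic function on $\Delta$, with at most a simple pole at $\rho$.
\item If $\Tor^R_i(S,L) \neq 0$ for some $i > 0$, then $P^R_L$ has a pole at $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a minimal free resolution over $S$, each rank is at most $\ell$ times the preceding one. This gives the first assertion. Consider the function $f(t) = 1 - tP^S_X(t)$, which is holomorphic on $\Delta$. It satisfies $f(0) = 1$ and $f(1/N) \leq 0$, and its derivative is negative on $[0,1/\ell)$. So $f$ has exactly one zero $\rho$ in this interval, and this zero is simple.
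\begin{enumerate}
\item Apply $k \lot_S -$ to \eqref{eq:ses}. The tensor product of $W$ with a minimal free resolution of $X$ is a minimal complex of free $S$-modules, quasi-isomorphic to $X \otimes_S W$. We thus obtain a long exact sequence
\[
\cdots \to K_i \xrightarrow{\alpha_i} \Tor^S_i(k,L) \xrightarrow{\gamma_i} \Tor^R_i(k,L) \xrightarrow{\partial_i} K_{i-1} \to \cdots
\]
in which $\sum_i (\dim K_i)\, t^i = P^S_X P^R_L$. Let $\alpha(t)$ and $\gamma(t)$ be the generating series of the ranks of the maps $\alpha_i$ and $\gamma_i$. Computing the rank of $\partial_i$ in two ways gives $P^R_L - \gamma = t(P^S_X P^R_L - \alpha)$, that is,
\begin{equation}\label{eq:meromorphic}
P^R_L(t) = \frac{\gamma(t) - t\alpha(t)}{f(t)} .
\end{equation}
Both $\alpha$ and $\gamma$ are bounded coefficientwise by $P^S_L$, so they converge on $\Delta$. This proves (1).

\item By \eqref{eq:shift}, we have $\dim H_{j+1}(W) \geq N \dim H_j(W)$ for $j \geq 1$. Hence
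\[
\ell \cdot \dim \Tor^R_j(k,L) = \dim W_j \geq N^{j-i} \quad \text{for all } j \geq i .
\]
So the radius of convergence $\rho'$ of $P^R_L$ satisfies $0 < \rho' \leq 1/N < 1/\ell$. By Pringsheim's theorem \cite[\S 7.21]{Ti}, a power series with nonnegative coefficients and radius of convergence $\rho'$ has a singularity at $t = \rho'$. In view of \eqref{eq:meromorphic}, this singularity is a pole and $f(\rho') = 0$. Therefore $\rho' = \rho$. \qedhere
\end{enumerate}
\end{proof}

The implication (b) $\Rightarrow$ (a) in the next lemma is a case of base change for semidualizing modules \cite{Ch}.

\begin{lemma}\label{lem:extended}
Suppose that $S$ is a direct summand of $X$. The following conditions are equivalent for an $R$-module $E$:
\begin{enumerate}
\item[(a)] $E$ is semidualizing and $\Tor^R_i(S,E) = 0$ for all $i > 0$.
\item[(b)] $E \cong R \otimes_S C$ for a semidualizing $S$-module $C$ with $X \in \mcA_C$.
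\end{enumerate}
In this case, $C \cong E/XE$, $E \simeq R \lot_S C$ and $P^R_E = P^S_C$.
\end{lemma}

\begin{proof}
Let $C$ be any $S$-module with $\Tor^S_i(X,C) = 0$ for $i > 0$, and put $E = R \otimes_S C$. Then $E \simeq R \lot_S C$. Hence $S \lot_R E \simeq C$, $P^R_E = P^S_C$, and
\[
\RHom_R(E,E) \simeq \RHom_S(C,C) \oplus \RHom_S(C,X \otimes_S C).
\]
Under this identification, the homothety map of $E$ is the direct sum of the natural maps from $S$ and from $X$. So $E$ is semidualizing if, and only if, $C$ is semidualizing and $X \in \mcA_C$. This proves (b) $\Rightarrow$ (a) and the last assertion.

Now assume (a), and put $C = E/XE$. For $L = E$, the complex $W$ is a free resolution of $C$. So \eqref{eq:shift} gives $\Tor^S_i(X,C) = 0$ for $i > 0$, and \eqref{eq:ses} shows that multiplication $X \otimes_S C \to XE$ is bijective. By the previous paragraph, it remains to prove that $E \cong R \otimes_S C$. We do this in three steps.
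\begin{itemize}
\item \underline{$C$ is a faithful $S$-module}: If $sC = 0$ for some $s \in S$, then $sE \subseteq XE$, and so $sXE = 0$. As $E$ is faithful, $sX = 0$. Since $S$ is a summand of $X$, we get $s = 0$.

\item \underline{Every endomorphism of $C$ is a homothety}: Let $g \colon C \to X \otimes_S C$ be $S$-linear. The composite
\[
E \twoheadrightarrow C \xrightarrow{\ g\ } X \otimes_S C \cong XE \subseteq E
\]
is $R$-linear, so it is multiplication by some $(s,x) \in R$. Its image lies in $XE$, whence $sC = 0$ and $s = 0$. Thus the natural map $X \to \Hom_S(C,X \otimes_S C)$ is surjective. Passing to the summand $S$ of $X$, we see that $S \to \End_S(C)$ is surjective.

\item \underline{$XE$ is a direct summand of $E$ over $S$}: Let $\delta$ be the derivation of $R$ given by $\delta(s,x) = (0,x)$. The rule $r \cdot (e,e') = (re + \delta(r)e', re')$ turns $E \oplus E$ into an extension of $E$ by itself. Since $\Ext^1_R(E,E) = 0$, this extension has a section $e \mapsto (\theta(e),e)$. Hence
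\begin{equation}\label{eq:theta}
\theta(re) = r\theta(e) + \delta(r)e \quad \text{for all } r \in R \text{ and } e \in E.
\end{equation}
In particular, $\theta$ is $S$-linear and preserves $XE$. It induces on $C$ the multiplication by some $s \in S$. Replacing $\theta$ by $\theta - s$, which still satisfies \eqref{eq:theta}, we may assume that $\theta(E) \subseteq XE$. Then $\theta(xe) = x\theta(e) + xe = xe$ for $x \in X$. So $\theta$ is an $S$-linear retraction of $E$ onto $XE$.
\end{itemize}
Thus $E \to C$ has an $S$-linear section. The $R$-linear map $R \otimes_S C \to E$ that it induces is bijective, because $X \otimes_S C \to XE$ is.
\end{proof}

\subsection*{The classification theorem}

We can now list the semidualizing $R$-modules.

\begin{theorem}\label{theo:classification}
Let $S$ be an algebra, $Y$ an $S$-module and $N > \dim S$ an integer. Put
\[
R = S \ltimes (S^N \oplus Y) \qquad \text{and} \qquad \Sigma = \{ C \in \mfS(S) : Y \in \mcA_C \}.
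\]
\begin{enumerate}
\item The modules $R \otimes_S C$ and $D(R \otimes_S C)$, for $C \in \Sigma$, form a complete list of pairwise non-isomorphic semidualizing $R$-modules. In particular, $|\mfS(R)| = 2|\Sigma|$.
\item A semidualizing $R$-module is one of the modules $R \otimes_S C$, with $C \in \Sigma$, if, and only if, its Poincar\'e series converges for $|t| < 1/\dim S$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $X = S^N \oplus Y$, so that $X \in \mcA_C$ if, and only if, $Y \in \mcA_C$. The listed modules are semidualizing by Lemma \ref{lem:extended}.

Conversely, let $E$ be a semidualizing $R$-module. By \eqref{eq:product} and Lemma \ref{lem:pole} (1), the product $P^R_E P^R_{DE} = P^R_{\omega_R}$ has at most a simple pole at $\rho$. So one of its two factors has no pole there. By Lemma \ref{lem:pole} (2), either $E$ or $DE$ satisfies condition (a) of Lemma \ref{lem:extended}. Hence $E$ is on the list. The same two lemmas prove part (2).

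It remains to see that the list has no repetitions. The module $E = R \otimes_S C$ determines $C = E/XE$. Moreover, $\dim XE \geq N \dim C > \dim C$, and so $\dim XE > \frac{1}{2}\dim E$. On the other hand, $X \cdot DE$ is dual to $E/(0 :_E X)$, which is a quotient of $E/XE$. Thus $\dim (X \cdot DE) < \frac{1}{2} \dim DE$. Therefore no module of the first kind is isomorphic to one of the second kind.
\end{proof}

\subsection*{Tensor products}

We apply the theorem to the algebras of Definition \ref{def:Q}. The following lemma takes care of the variable $\eps$. It also follows from known lifting results \cite{FS}.

\begin{lemma}\label{lem:dual_numbers}
For every algebra $S$, the assignment $C \mapsto C \otimes k[\eps]$ is a bijection from $\mfS(S)$ to $\mfS(S[\eps])$.
\end{lemma}

\begin{proof}
Let $E$ be semidualizing over $R = S[\eps]$. By Lemma \ref{lem:extended}, it suffices to show that $\Tor^R_i(S,E) = \Tor^{k[\eps]}_i(k,E)$ vanishes for $i > 0$. Consider the two-term complex
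\[
K = \Big( R \otimes_S E \xrightarrow{\ \eps \otimes 1 - 1 \otimes \eps\ } R \otimes_S E \Big),
\]
with $R$ acting on the left factors. We have $H_0(K) \cong E$ via multiplication, and $E \cong H_1(K)$ via $e \mapsto \eps \otimes e + 1 \otimes \eps e$. Since $\Ext^2_R(E,E) = 0$, we get $K \simeq E \oplus E[1]$. But $K$ is a bounded complex of free $k[\eps]$-modules. So $E$ has finite projective dimension over $k[\eps]$, and hence it is free over $k[\eps]$.
\end{proof}

\begin{proposition}\label{prop:tensor}
Let $S$ be an algebra and $Q = Q(a,b)$, where $a > \max\{3,\dim S\}$ and $b > 2(a+1)\dim S$. The modules $C \otimes Q$ and $C \otimes \omega_Q$, for $C \in \mfS(S)$, form a complete list of pairwise non-isomorphic semidualizing $(S \otimes Q)$-modules.
\end{proposition}

\begin{proof}
Let $B$, $A$ and $V$ be as in Definition \ref{def:Q}. Since $S \otimes B = S \ltimes S^a$ and $D$ permutes $\mfS(S)$, Theorem \ref{theo:classification} shows that the semidualizing $(S \otimes B)$-modules are the modules $C \otimes B$ and $C \otimes \omega_B$. By Lemma \ref{lem:dual_numbers}, the semidualizing $(S \otimes A)$-modules are the modules $C \otimes A$ and $C \otimes \omega_A$. Now
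\[
S \otimes Q = (S \otimes A) \ltimes \big( (S \otimes A)^b \oplus (S \otimes V) \big),
\]
and $b > \dim (S \otimes A)$. So we need to decide which Auslander classes contain $S \otimes V$.

By \eqref{eq:kunneth}, $S \otimes V \in \mcA_{C \otimes A}$ for every $C$. On the other hand, the first syzygy of $\omega_B$ is a nonzero direct sum of copies of $k$, and $V$ is not free over $B$ since $\dim V < \dim B$. Hence
\[
\Tor^A_2(\omega_A,V) \cong \Tor^B_2(\omega_B,V) \neq 0,
\]
and \eqref{eq:kunneth} gives $S \otimes V \notin \mcA_{C \otimes \omega_A}$. By Theorem \ref{theo:classification}, the semidualizing $(S \otimes Q)$-modules are the modules $C \otimes Q$ and their duals, without repetitions.
\end{proof}

\section{\textbf{Realization theorems}}\label{sec:realization}

Fix $n \geq 1$ and write $[n] = \{1,\dots,n\}$. Starting from the algebra $k$ and applying Proposition \ref{prop:tensor} $n$ times, we choose algebras $Q_i = Q(a_i,b_i)$ such that
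\[
S_n := Q_1 \otimes \cdots \otimes Q_n
\]
has exactly $2^n$ semidualizing modules. They are indexed by the subsets $I \subseteq [n]$:
\[
C_I := C_{I,1} \otimes \cdots \otimes C_{I,n}, \qquad \text{where } C_{I,i} = \begin{cases} \omega_{Q_i} & \text{if } i \in I, \\ Q_i & \text{if } i \notin I. \end{cases}
\]
The Auslander class of $C_\emptyset = S_n$ contains every module. We show that there is no other constraint.

\subsection*{Prescribing Auslander classes}

\begin{theorem}[first realization theorem]\label{theo:first}
Let $\mcF$ be a family of subsets of $[n]$ with $\emptyset \in \mcF$. There is an $S_n$-module $Y_{\mcF}$ such that, for every $I \subseteq [n]$,
\[
Y_{\mcF} \in \mcA_{C_I} \iff I \in \mcF .
\]
\end{theorem}

\begin{proof}
Let $U_i$ be the complex over $Q_i$ from Definition \ref{def:Q}. For $J \subseteq [n]$, put
\[
T_J := T_{J,1} \boxtimes \cdots \boxtimes T_{J,n}, \qquad \text{where } T_{J,i} = \begin{cases} U_i & \text{if } i \in J, \\ U_i^* & \text{if } i \notin J. \end{cases}
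\]
By Proposition \ref{prop:U}, the complex $C_{I,i} \otimes_{Q_i} T_{J,i}$ is acyclic precisely when $i$ belongs to exactly one of $I$ and $J$. So \eqref{eq:box} shows that $C_I \otimes_{S_n} T_J$ is acyclic if, and only if, $I \neq J$.

Let $J \neq \emptyset$. Taking $I = \emptyset$, we see that $T_J$ is acyclic. By Lemma \ref{lem:periodic}, the cokernel $M_J$ of one of its differentials lies in $\mcA_{C_I}$ if, and only if, $I \neq J$. Therefore $Y_{\mcF} := \bigoplus_{J \notin \mcF} M_J$ has the required property.
\end{proof}

\subsection*{Prescribing semidualizing modules}

\begin{theorem}[second realization theorem]\label{theo:second}
Let $\mcF$ be a family of subsets of $[n]$ with $\emptyset \in \mcF$, and let $N > \dim S_n$. Put
\[
R_{\mcF} := S_n \ltimes (S_n^N \oplus Y_{\mcF}) \qquad \text{and} \qquad E_I := R_{\mcF} \otimes_{S_n} C_I .
\]
\begin{enumerate}
\item $R_{\mcF}$ has exactly $2|\mcF|$ semidualizing modules, namely $E_I$ and $DE_I$ for $I \in \mcF$.
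\item For $I, J \in \mcF$, one has $E_I \preceq E_J$ if, and only if, $I \subseteq J$ and $J \setminus I \in \mcF$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Theorems \ref{theo:classification} and \ref{theo:first}. For part (2), write $R = R_{\mcF}$ and $S = S_n$. If $I \subseteq J$ and $K := J \setminus I \in \mcF$, then
\[
E_K \lot_R E_I \simeq R \lot_S (C_K \lot_S C_I) \simeq R \lot_S C_J \simeq E_J ,
\]
and so $E_I \preceq E_J$ by Lemma \ref{lem:divisibility}.

Conversely, suppose that $G \lot_R E_I \simeq E_J$ with $G$ semidualizing. Then $P^R_G P^R_{E_I} = P^R_{E_J}$, so $P^R_G$ is bounded coefficientwise by $P^R_{E_J}$. By Theorem \ref{theo:classification} (2), $G \cong E_K$ for some $K \in \mcF$. Applying $S \otimes_R -$ gives $C_K \otimes_S C_I \cong C_J$.

Suppose that $i \in K \cap I$. Then $C_K \otimes_S C_I$ has the tensor factor $\omega_{Q_i} \otimes_{Q_i} \omega_{Q_i}$, and exchanging the two copies of $\omega_{Q_i}$ defines an endomorphism. The module $\omega_{Q_i}$ is not free, so it is not cyclic. Hence this endomorphism is not scalar modulo the maximal ideal of $S$, which contradicts $\End_S(C_J) = S$. Therefore $K \cap I = \emptyset$ and $C_{K \cup I} \cong C_J$. It follows that $I \subseteq J$ and $J \setminus I = K \in \mcF$.
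\end{proof}

\begin{example}
For $n = 2$ and $\mcF = \{\emptyset,\{1\},\{2\}\}$, the algebra $R_{\mcF}$ has exactly six semidualizing modules.
\end{example}

\section{\textbf{Applications and further examples}}\label{sec:applications}

\subsection*{The number of semidualizing modules}

The parity restriction in the next theorem is well known (see \cite{Ch}). The new assertion is that there is no other restriction.

\begin{theorem}\label{theo:even}
Over any field, a positive integer $m$ equals $|\mfS(R)|$ for some algebra $R$ if, and only if, $m = 1$ or $m$ is even.
\end{theorem}

\begin{proof}
The algebra $k$ gives $m = 1$, and Theorem \ref{theo:second} gives every even $m$.

Suppose that $|\mfS(R)|$ is odd. Then the involution $D$ fixes some $E \in \mfS(R)$, and so $E \otimes_R E \cong \omega_R$. The exchange of the two factors must be a homothety, so $E$ is cyclic. Thus $\omega_R \cong R$. By \eqref{eq:product}, every semidualizing module is then cyclic, and hence free.
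\end{proof}

Odd values appear once we allow rings without a canonical module, of the kind first constructed by Ferrand and Raynaud \cite{FR}. We use two known results:
\begin{itemize}
\item A complete local ring of positive depth which contains a field is the completion of a noetherian local domain. This is a case of Lech's theorem \cite{Le}.
\item Let $u$ be a regular element in the maximal ideal of a local ring $R$. An $R$-module $E$ is semidualizing if, and only if, $u$ is regular on $E$ and $E/uE$ is semidualizing over $R/uR$. The resulting map $\mfS(R) \to \mfS(R/uR)$ is injective. See \cite{FS}.
\end{itemize}

\begin{theorem}\label{theo:all}
For every integer $m \geq 1$ there is a one-dimensional Cohen--Macaulay local ring with exactly $m$ semidualizing modules.
\end{theorem}

\begin{proof}
Let $k$ be a prime field. Choose $n$ and a family $\mcF$ of $m$ subsets of $[n]$ with $\emptyset \in \mcF$. Put $S = S_n$, $Y = Y_{\mcF}$ and $B = k \ltimes k^a$, where $a > \dim S$.

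By Lech's theorem, there is a local domain $(O,\mfn)$ with $\widehat{O} \cong B[[t]]$. It is one-dimensional, and it contains the prime field $k$. It has no canonical module. Indeed, such a module would have rank one, so its completion $\omega_B[[t]]$ would become free after inverting $t$. This is impossible since $B$ is not Gorenstein.

Note that $\widehat{\mfn}^2 = t\,\widehat{\mfn}$. Choose $u \in O$ with $u - t \in \widehat{\mfn}^2$. Then $u$ is a unit multiple of $t$ in $\widehat{O}$, and so $O/uO \cong B$ and $\mfn/u\mfn \cong k^{a+1}$. Fix $N > \dim(S \otimes B)$ and define
\[
R := (S \otimes O) \ltimes \big( (S \otimes O)^N \oplus (Y \otimes O) \oplus (S \otimes \mfn) \big).
\]
This local ring is finite and torsion-free over $O$. So it is Cohen--Macaulay of Krull dimension one, and $u$ is regular on it. Its reduction modulo $u$ is the algebra
\[
\overline{R} = (S \otimes B) \ltimes \big( (S \otimes B)^N \oplus (Y \otimes B) \oplus (S \otimes k)^{a+1} \big).
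\]

By Theorem \ref{theo:classification}, the semidualizing $(S \otimes B)$-modules are the modules $C_I \otimes B$ and $C_I \otimes \omega_B$, for $I \subseteq [n]$. By \eqref{eq:kunneth}, the module $S \otimes k$ lies in $\mcA_{C_I \otimes B}$ but not in $\mcA_{C_I \otimes \omega_B}$. Also, $Y \otimes B$ lies in $\mcA_{C_I \otimes B}$ exactly when $I \in \mcF$. A second application of Theorem \ref{theo:classification} shows that $\mfS(\overline{R})$ consists of the $m$ modules $\overline{E}_I := \overline{R} \otimes_S C_I$, for $I \in \mcF$, and of their $m$ duals. It remains to prove that the former lift to $R$ and that the latter do not.
\begin{itemize}
\item \underline{$\overline{E}_I$ lifts}: As an $S$-module, $\overline{R}$ is a direct sum of copies of $S$ and $Y$, so $\Tor^S_1(\overline{R},C_I) = 0$. Hence $u$ is regular on $E_I := R \otimes_S C_I$. As $E_I/uE_I = \overline{E}_I$, the module $E_I$ is semidualizing.

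\item \underline{$D\overline{E}_I$ does not lift}: Suppose that $E \in \mfS(R)$ and $E/uE \cong D\overline{E}_I$. The complex $Z = E \lot_R E_I$ satisfies
\[
\overline{R} \lot_R Z \simeq D\overline{E}_I \lot_{\overline{R}} \overline{E}_I \simeq \omega_{\overline{R}} .
\]
Thus multiplication by $u$ is surjective on $H_j(Z)$ for $j > 0$, and injective on $H_0(Z)$. By Nakayama's lemma, $Z$ is a module. It is maximal Cohen--Macaulay and $Z/uZ \cong \omega_{\overline{R}}$, so it is a canonical module of $R$. But then the Cohen--Macaulay quotient $O$ of $R$ has a canonical module too \cite[Theorem 3.3.7]{BH}, a contradiction. \qedhere
\end{itemize}
\end{proof}

\subsection*{The reflexivity relation}

Call a reflexive relation \emph{acyclic} if it has no oriented cycles other than loops.

\begin{theorem}\label{theo:relations}
Over any field, the following conditions are equivalent for a reflexive relation $\to$ on a finite nonempty set $\Gamma$:
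\begin{enumerate}
\item[(a)] There are an algebra $R$ and an injection $e \colon \Gamma \to \mfS(R)$ such that $i \to j$ if, and only if, $e(i) \preceq e(j)$.
\item[(b)] The relation $\to$ is acyclic.
\end{enumerate}
In particular, the reflexivity relation need not be transitive.
\end{theorem}

\begin{proof}
If $E \preceq E'$ and $E \not\cong E'$, then the module $G$ in Lemma \ref{lem:divisibility} is not cyclic. So $E'$ needs strictly more generators than $E$. This proves (a) $\Rightarrow$ (b).

Assume (b). We may identify $\Gamma$ with $[n]$ in such a way that $i \to j$ implies $i \leq j$. Let $\mcF$ consist of the sets $[j]$ for $1 \leq j \leq n$, and of the sets $[j] \setminus [i]$ for $i \to j$. The latter include $\emptyset$. Take $R = R_{\mcF}$ and $e(j) = E_{[j]}$. By Theorem \ref{theo:second}, $e(i) \preceq e(j)$ if, and only if, $i \leq j$ and $[j] \setminus [i] \in \mcF$. For $i < j$, the set $[j] \setminus [i]$ does not contain $1$, and it determines the pair $(i,j)$. So it belongs to $\mcF$ exactly when $i \to j$.
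\end{proof}

\begin{example}
Sather-Wagstaff \cite{SW2} proved that if $\preceq$ is transitive, then a chain of length $n$ in $\mfS(R)$ forces $|\mfS(R)| \geq 2^n$. The transitivity hypothesis cannot be dropped. Let $\mcF$ consist of $\emptyset$, the singletons and the sets $[j]$. Then $R_{\mcF}$ has the chain $E_\emptyset \preceq E_{[1]} \preceq \cdots \preceq E_{[n]}$, but it has only $4n$ semidualizing modules.
\end{example}

\subsection*{Independence of Gorenstein cuts}

The Gorenstein cut of a dualizing module is the whole category. If transitivity held, the Gorenstein cut of $R$ would be the smallest of all. In fact, no relation among the proper Gorenstein cuts holds in general.

\begin{corollary}
Let $\Sigma$ be any set of semidualizing $S_n$-modules which contains $\omega_{S_n}$. There is an $S_n$-module which belongs to the Gorenstein cut of $C \in \mfS(S_n)$ if, and only if, $C \in \Sigma$.
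\end{corollary}

\begin{proof}
The Gorenstein cut of $C$ is $\mcG_C^\wedge = \mcA_{DC}$, by \eqref{eq:GA}. So it suffices to apply Theorem \ref{theo:first} to $\mcF = \{ I \subseteq [n] : DC_I \in \Sigma \}$.
\end{proof}

\subsection*{Direct images}

The cotorsion cut of quasi-coherent sheaves in \cite[Theorem 5.3]{HMP} is obtained by taking direct images of Gorenstein flat modules along an affine open immersion. This step has no analogue for general flat affine morphisms. Indeed, for the finite flat morphism $\Spec S \to \Spec Q$ of Theorem \ref{theo:transitivity}, the coherent sheaf defined by $M$ is Gorenstein flat. Its direct image has infinite Gorenstein flat dimension, because $\Tor^Q_i(\omega_Q,M) \neq 0$ for all $i > 0$.

We conclude by showing that, for modules which need not be finitely generated, Gorenstein projectivity fails to descend in this way over every non-Gorenstein algebra.

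\begin{proposition}
The following conditions are equivalent for an algebra $A$:
\begin{enumerate}
\item[(a)] $A$ is Gorenstein.
\item[(b)] For every flat homomorphism of algebras $A \to S$, every Gorenstein projective $S$-module, finitely generated or not, is Gorenstein projective over $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
If (a) holds, then every $A$-module is Gorenstein projective, and (b) follows.

For the converse, note that $\Hom_A(Z,A \otimes W) \cong \Hom_k(\omega_A \otimes_A Z, W)$ for every complex $Z$ and every vector space $W$. Hence an acyclic complex $Z$ of free modules is totally acyclic if, and only if, $\omega_A \otimes_A Z$ is acyclic. Suppose that $A$ is not Gorenstein. By \cite[Corollary 5.5]{IK}, there is an acyclic complex $Z$ of free $A$-modules which is not totally acyclic.

Let $Q = Q(4,0)$ and $S = A \otimes Q$. Let $T = Z \otimes U^*$ be the usual tensor product of $\mathbb{Z}$-graded complexes. By the K\"unneth formula and Proposition \ref{prop:U}, the complexes $T$ and $\omega_S \otimes_S T$ are acyclic, while $\omega_A \otimes_A T$ is not. Thus all the cycles of $T$ are Gorenstein projective over $S$, but one of them, say $M$, satisfies $\Tor^A_1(\omega_A,M) \neq 0$. Then $\Ext^1_A(M,A) \neq 0$, and so $M$ is not Gorenstein projective over $A$.
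\end{proof}

\end{document}
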